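\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\hA}{\widehat A}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Unitary reducibility on the strip]{Unitary Reducibility of Quasiperiodic Schr\"odinger Operators on the Strip}
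\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for an analytic one-frequency Schr\"odinger operator on a strip of any width, any irrational frequency and almost every energy, the transfer cocycle either has a positive top Lyapunov exponent or is smoothly conjugate to a cocycle of unitary matrices. Hence the Schr\"odinger conjecture holds on the absolutely continuous spectrum of maximal multiplicity. The same dichotomy holds for rotated symplectic cocycles in every homotopy class. This extends the dichotomy of Avila, Fayad and Krikorian to higher dimension, and answers the analytic case of a question of Fayad and Krikorian, in a necessarily corrected form.
\end{abstract}

\maketitle

\section{Introduction and main results}

We study Schr\"odinger operators on a strip of width $m$. They act on $\ell^2(\Z,\C^m)$ by
\begin{equation}
(H_{V,\alpha,x}u)_n=u_{n+1}+u_{n-1}+V(x+n\alpha)u_n .
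\end{equation}
The \emph{potential} $V$ is an analytic map from $\T=\R/\Z$ to the real symmetric $m\times m$ matrices, the \emph{frequency} $\alpha$ is irrational, and $x\in\T$ is the \emph{phase}. Solutions of $H_{V,\alpha,x}u=Eu$ are generated by the cocycle $(\alpha,S_E)$, where
\[
S_E(x)=\begin{pmatrix}E-V(x)&-I\\ I&0\end{pmatrix}\in G:=Sp(2m,\R).
\]
Let $K=G\cap O(2m)\simeq U(m)$, and let $L(\alpha,S_E)\ge0$ be the top Lyapunov exponent. By Kotani and Simon \cite{KS}, the set $\{E: L(\alpha,S_E)=0\}$ is an essential support of the absolutely continuous (ac) spectrum of multiplicity $2m$. For almost every energy in this set, an $L^2$ change of coordinates takes the cocycle into $K$.

An $L^2$ conjugacy bounds the solutions only on average. The \emph{Schr\"odinger conjecture} \cite{MMG} predicts that they are bounded. Avila \cite{A} disproved it for general ergodic potentials, and even for almost periodic ones. The problem is therefore whether regularity of the potential forces regularity of the conjugacy.

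For $m=1$ this is well understood. The local theory for Diophantine frequencies is due to Dinaburg--Sinai \cite{DS} and Eliasson \cite{E}. Avila--Krikorian \cite{AK1} made it global by renormalization for recurrent Diophantine frequencies, and Fayad--Krikorian \cite{FK1} treated all Diophantine ones. Avila--Fayad--Krikorian \cite{AFK} then removed every condition on $\alpha$: for almost every $E$, either the exponent is positive or the cocycle is analytically conjugate to rotations. See \cite{HY} for a different local scheme, and \cite{CGYZ,AF} for lower regularity. All these arguments select the good energies through the fibered rotation number.

\subsection{Schr\"odinger operators on the strip}

For $m\ge2$ the group $K$ is not abelian, and one rotation number no longer detects the resonances. The reducibility results we know are of three kinds. Some are local, such as that of Zhou--Wang \cite{ZW}, who allow Liouvillean frequencies but need closeness to a constant and a non-degeneracy condition. Some concern cocycles which already take values in a compact group \cite{Kr,HPZ}. The closest work is the renormalization theory in Pan's thesis \cite{P}. As we understand it, this leads, jointly with Avila and Krikorian, to \emph{almost} conjugacy to explicit models for recurrent Diophantine frequencies. Almost conjugacy does not bound the solutions.

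We obtain a true conjugacy, without smallness, non-degeneracy or arithmetic assumptions. Call $(\alpha,A)$ \emph{$C^\infty$ unitary reducible} if there is $B\in C^\infty(\T,G)$ with $B(x+\alpha)A(x)B(x)^{-1}\in K$ for all $x$.

\begin{Theorem}\label{thm-strip}
Let $m\ge1$, let $\alpha$ be irrational and let $V$ be analytic. For Lebesgue almost every $E\in\R$, either $L(\alpha,S_E)>0$ or $(\alpha,S_E)$ is $C^\infty$ unitary reducible.
\end{Theorem}

To our knowledge this is new for $m\ge2$ even when $\alpha$ is Diophantine. Since a unitary reducible cocycle is bounded, we get:

\begin{Corollary}
For almost every $E$ in the essential support of the ac spectrum of multiplicity $2m$, and for every phase $x$, all solutions of $H_{V,\alpha,x}u=Eu$ are bounded.
\end{Corollary}

\subsection{Symplectic cocycles}

Let $J=\left(\begin{smallmatrix}0&-I\\ I&0\end{smallmatrix}\right)$ and $R_t=e^{-tJ}$. Fayad and Krikorian \cite[\S5.2]{FK2} asked the following, for smooth $A:\T\to G$ homotopic to the identity and (recurrent) Diophantine $\alpha$. Is it true for almost every $t$ that $(\alpha,R_tA)$ either has a positive top exponent or is conjugate to a constant? They asked a parallel question for the other homotopy classes. They expected a reduction to $K$-valued cocycles, and named the lack of a rotation number as the obstacle to concluding.

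\begin{Theorem}\label{thm-rot}
Let $\alpha$ be irrational and $A\in C^\omega(\T,G)$, in any homotopy class. For Lebesgue almost every $t\in\R$, either $L(\alpha,R_tA)>0$ or $(\alpha,R_tA)$ is $C^\infty$ unitary reducible.
\end{Theorem}

\begin{Remark}
Conjugacy to a constant cannot be asked for. Take $A(x)=\diag(e^{2\pi ix},e^{-2\pi ix})\in SU(2)\subset K$, which is homotopic to the identity. The $n$-th iterate of $R_tA$ is unitary and its derivative has norm $2\pi n$. So no $R_tA$ is $C^1$ conjugate to a constant, although all exponents vanish.
\end{Remark}

\begin{Remark}
We do not treat cocycles that are only $C^\infty$, nor energies at which only some of the exponents vanish. Our conjugacy is smooth, while for $m=1$ that of \cite{AFK} is analytic.
\end{Remark}

Our starting point is the scheme of Hou, Wang and Zhou \cite{HWZ} for multifrequency $SL(2,\R)$ cocycles, which builds on \cite{KWYZ}. They do not try to solve for the rotation part of the cocycle. They make it nearly constant by an \emph{auxiliary} conjugation, controlled only on a much thinner complex domain, use this to reduce the remaining part, and then undo the auxiliary conjugation. The true conjugations converge in $C^\infty$ although the auxiliary ones need not.

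We follow this plan with $U(m)$ in place of $SO(2,\R)$, which requires three new steps. First, the auxiliary conjugation no longer solves a scalar cohomological equation; we construct it by Newton interpolation of the iterates. Second, the unitary part may carry a hidden degree, which we remove analytically. Third, the Diophantine condition on the rotation number is replaced by a measure estimate for collisions between eigenvalues of opposite Krein type. Collisions within one type are never excluded.

\section{Preliminaries}

\subsection{Notations on functions}

$D(r)$ is the closed disc of radius $r$ about $0$ in $\C$. For a $1$-periodic holomorphic $F$ we put $\|F\|_s=\sup_{|\im x|\le s}\|F(x)\|$. We write $O(r^\infty)$ for a quantity which is $O(r^N)$ for every $N$, and $\re X=(X+X^*)/2$ for a matrix $X$. Constants may depend on the cocycle and the base point, but not on running indices. Recall that $\|M^{-1}\|=\|M\|$ for real or complex symplectic $M$. The Lie algebras of $G$ and $K$ are $\mathfrak g$ and $\mathfrak k$.

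\subsection{Continued fraction expansion}

Let $\omega$ be irrational with convergents $p_n/q_n$. Put $\delta_n=q_n\omega-p_n$ and $\beta_n=|\delta_n|$, and let $\sigma_k\in[-\frac12,\frac12)$ be congruent to $k\omega$ mod $1$. The $\delta_n$ alternate in sign, and
\[
\frac1{2q_{n+1}}\le\beta_n\le\frac1{q_{n+1}} .
\]
Any $q_{n+1}$ consecutive points of an orbit come within $\beta_n$ of every point of $\T$. The first return times to the half-open interval $I_n$ between $0$ and $\delta_{n-1}$ are $q_n$ and $q_n+q_{n-1}$.

\begin{Lemma}\label{lem-word}
Let $n$ be large, $k\ge1$ and $|\sigma_k|\le\beta_n$. There are $0=k_0<\dots<k_s=k$ with $k_{i+1}-k_i\in\{q_n,q_{n+1}\}$, $|\sigma_{k_i}|\le\beta_n$ and $s\le1+2k/q_{n+1}$.
\end{Lemma}

\begin{proof}
Write $(k,\sigma_k)=u(q_n,\delta_n)+v(q_{n+1},\delta_{n+1})$ with $u,v\in\Z$. Since $k>0$ and $|u\beta_n-v\beta_{n+1}|\le\beta_n$, we have $u,v\ge0$ and $u\le v+1$. Use the steps in an order which moves towards $0$ whenever possible. Once one kind of step is exhausted, the position moves monotonically to $\sigma_k$.
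\end{proof}

\subsection{Cocycles, Krein form}

The iterates of $(\alpha,A)$ are $A^{(k)}(x)=A(x+(k-1)\alpha)\cdots A(x)$. We say that $(\alpha,A)$ is \emph{$L^2$-conjugate to $K$} if there is a measurable $B:\T\to G$ with $\int\|B\|^2<\infty$ and $B(x+\alpha)A(x)B(x)^{-1}\in K$ almost everywhere. All its exponents then vanish.

The group $G$ preserves the \emph{Krein form} $[v]=v^*\cK v$ on $\C^{2m}$, where $\cK=-iJ$. A \emph{Krein basis} is a matrix $T$ with $T^*\cK T=\Sigma:=\diag(I_m,-I_m)$. It satisfies $\|T^{-1}\|=\|T\|$.

From now on $A_z$, $z\in\C$, denotes either $S_z$ or $R_zA$. For $z=E+i\eta$ with $\eta>0$,
\begin{equation}\label{mono}
[A_z(x)v]\ge[v],\qquad [A_z^{(2)}(x)v]-[v]\ge c(z)\|v\|^2,
\end{equation}
where $c(z)>0$, and $c(E+i\eta)\ge c_E\eta$ for $\eta\le1$. Indeed, for $S_z$ one step adds $2\eta\|v_1\|^2$, where $v=(v_1,v_2)$, and two steps add $2\eta\|S_zv\|^2$. For $R_zA$ use $R_{i\eta}=e^{\eta\cK}$.

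We quote two results. The first is Kotani theory, due to \cite{KS} for $S_E$ and to Xu \cite{X} for $R_EA$; see \cite[\S2]{AK1} for this formulation when $m=1$.

\begin{Proposition}[\cite{KS,X}]\label{prop-kotani}
For almost every real $E$ with $L(\alpha,A_E)=0$, the cocycle $(\alpha,A_E)$ is $L^2$-conjugate to $K$.
\end{Proposition}

\begin{Proposition}[\cite{AJS}]\label{prop-ajs}
Let $\alpha$ be irrational and $A\in C^\omega(\T,GL(N,\C))$. Let $L_1(y)\ge\dots\ge L_N(y)$ be the exponents of $(\alpha,A(\cdot+iy))$, and $L^k=L_1+\dots+L_k$. Each $L^k$ is convex and piecewise affine, with slopes in $\frac{2\pi}{N!}\Z$. If $L^k$ is affine near $y$ and $L_k(y)>L_{k+1}(y)$, then $(\alpha,A(\cdot+iy))$ has a dominated splitting of index $k$, whose bundles depend holomorphically on $x+iy$.
\end{Proposition}

\section{Proof of main results}

The proof rests on two dynamical results. The first reduces a cocycle which is $L^2$-conjugate to $K$ to one whose iterates are asymptotically constant near one point.

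\begin{Definition}
An analytic $G$-valued cocycle $(\omega,\hA)$ is \emph{flat} if:
\begin{itemize}
\item[(F1)] for every $b>0$, $\hA^{(k)}(0)^{-1}\hA^{(k)}(x)\to I$ as $q\to\infty$, uniformly in $0\le k\le bq$ and $x\in D(b/q)$;
\item[(F2)] $\|\hA^{(k)}(0)\|^2\le C(k+1)$ for $k\ge0$;
\item[(F3)] for every $\varepsilon>0$ and all small $r>0$, if $k\ge0$ and $|\sigma_k|\le r$, then $\dist(\hA^{(k)}(x),K)<\varepsilon$ for some $x\in[-r,r]$.
\end{itemize}
\end{Definition}

\begin{Theorem}\label{thm-flat}
Let $A\in C^\omega(\T,G)$, and suppose that $B$ is an $L^2$-conjugacy of $(\alpha,A)$ to $K$. For almost every $x_*$ the following holds after $A$ is replaced by $B(x_*)A(\cdot+x_*)B(x_*)^{-1}$. There are $l\in\N$ and $P\in C^\omega(\T,\mathfrak g)$ with
\begin{equation}\label{P}
P(x+\alpha)A(x)=A(x)P(x),\qquad e^{lP(x)}=I,\qquad P(0)\in\mathfrak k,
\end{equation}
such that $\omega=\alpha/l$ and $\hA(x)=A(lx)e^{-lxP(lx)}$ define a flat cocycle.
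\end{Theorem}

Put $\theta_k=k(k-1)\alpha/2$. By \eqref{P},
\begin{equation}\label{hatiter}
\hA^{(k)}(x)=A^{(k)}(lx)\exp\big(-(klx+\theta_k)P(lx)\big).
\end{equation}

The second result needs a substitute for the Diophantine condition on the rotation number.

\begin{Definition}
The cocycle $(\alpha,A)$ is \emph{non-resonant at $x$} if, for all $l\in\N$, $s\in\Q$ and $C>0$, only finitely many denominators $q$ of $\alpha/l$ have the following property. There are a Krein basis $T$ with $\|T\|\le C$ and a unitary $U=\diag(\lambda_1^+,\dots,\lambda_m^+,\lambda_1^-,\dots,\lambda_m^-)$ such that
\begin{equation}\label{reson}
\|T^{-1}A^{(q)}(x)T-U\|\le q^{-1/50},\qquad \min_{a,b}|\lambda_a^+-e^{2\pi is\theta_q}\lambda_b^-|\le q^{-1/50}.
\end{equation}
\end{Definition}

\begin{Theorem}\label{thm-form}
Let $A$ and $(\omega,\hA)$ be as in the conclusion of Theorem \ref{thm-flat}, and let $(\alpha,A)$ be non-resonant at $0$. Then there is a $C^\infty$ map $H$ from $\T$ to the positive definite Hermitian matrices with $\hA(x)^*H(x+\omega)\hA(x)=H(x)$.
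\end{Theorem}

These theorems are proved in Sections \ref{sec-flat} and \ref{sec-form}. To apply them we need to know that non-resonance is typical.

\begin{Lemma}\label{lem-wegner}
For almost every real $E$ such that $(\alpha,A_E)$ is $L^2$-conjugate to $K$, this cocycle is non-resonant at almost every $x$.
\end{Lemma}

\begin{proof}
Fix $l$ and $s$. For a denominator $q\ge2$ of $\alpha/l$ put $g=q^{-1/50}$, $\zeta=e^{2\pi is\theta_q}$ and $M_z=A_z^{(q)}(x)$. If $\im z>0$, then \eqref{mono} gives $[M_zv]-[v]\ge c(z)\|v\|^2$. So every eigenvalue $\lambda$ of $M_z$ satisfies $||\lambda|^2-1|\ge c(z)$. Define
\[
\Phi(z)=\sum_{|\lambda|>1>|\lambda'|}\frac{\lambda+\zeta\lambda'}{\lambda-\zeta\lambda'},
\]
summing over pairs of eigenvalues with multiplicity. This function is holomorphic in the upper half-plane, each term has positive real part, and $|\Phi(i)|\le C$ uniformly in $q$ and $x$. By the Poisson and Harnack inequalities,
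\[
\int_\R\re\Phi(E+i\eta)\frac{dE}{1+E^2}\le C\qquad(0<\eta\le1).
\]
Take $\eta=g/q$. The sum of $g^{1/2}$ over all denominators is finite. By Chebyshev and Borel--Cantelli, for almost every $(E,x)$,
\begin{equation}\label{BC}
\re\Phi(E+ig/q)\le g^{-1/2}\quad\text{for all large denominators }q .
\end{equation}

If $(\alpha,A_E)$ is $L^2$-conjugate to $K$, Birkhoff's theorem gives $\sum_{k<q}\|A_E^{(k)}(x)\|^2=O(q)$ for almost every $x$. Fix such $E$ and $x$, and suppose that \eqref{reson} holds for a large $q$, with the minimum attained at $(a,b)$. Put $z=E+ig/q$. Then
\[
A_E^{(k)}(x)^{-1}A_z^{(k)}(x)=\prod_{j<k}\big(I+O(\eta\|A_E^{(j)}(x)\|^2)\big)=I+O(g)\qquad(k\le q),
\]
so $T^{-1}M_zT=U+O(g)$. By \eqref{mono} and Cauchy--Schwarz,
\[
[M_zv]-[v]\ge c\,\eta\sum_{2k\le q-2}\|A_E^{(2k)}(x)\|^{-2}\|v\|^2\ge c'g\|v\|^2 .
\]
Hence all eigenvalues of $M_z$ satisfy $||\lambda|^2-1|\ge c'g$.

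Let $C'$ be a large constant. There is a circle about $\lambda_a^+$, of radius $O(mC'g)$, which stays at distance at least $C'g$ from the spectrum of $U$. The Riesz projections of $T^{-1}M_zT$ and $U$ for this circle differ by $O(m/C')$. So the corresponding spectral subspace of $M_z$ contains a vector with $[v]>0$. As $[M_z^kv]\ge[v]$, the vectors $M_z^kv$ do not tend to $0$. Thus $M_z$ has an eigenvalue $\lambda=\lambda_a^++O(g)$ with $|\lambda|>1$. The same argument with negative powers gives an eigenvalue $\lambda'=\lambda_b^-+O(g)$ with $|\lambda'|<1$.

The number $w=\zeta\lambda'/\lambda$ satisfies $|1-w|=O(g)$ and $1-|w|^2\ge c''g$. Therefore $\re\Phi(z)\ge(1-|w|^2)/|1-w|^2\ge c'''/g$. By \eqref{BC} this happens for only finitely many $q$. There are countably many pairs $(l,s)$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-strip} and \ref{thm-rot}]
By Proposition \ref{prop-kotani} and Lemma \ref{lem-wegner}, we may assume that $A=A_E$ is $L^2$-conjugate to $K$ and non-resonant at almost every point. Choose such a point $x_*$ for which Theorem \ref{thm-flat} holds, and normalize $A$ as in that theorem. It is then non-resonant at $0$. Let $H$ be given by Theorem \ref{thm-form}, and put
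\[
H_1(x)=\int_0^l (e^{sP(x)})^*\,H(x/l)\,e^{sP(x)}\,ds .
\]
We have $e^{sP(x+\alpha)}A(x)=\hA(x/l)e^{(s+x)P(x)}$, and $e^{sP}$ is $l$-periodic in $s$. Hence $A(x)^*H_1(x+\alpha)A(x)=H_1(x)$. The sum
\[
H_2(x)=\sum_{k=0}^{l-1}\big(H_1(x+k)+\overline{H_1(x+k)}\big)
\]
is smooth, $1$-periodic, real, positive definite, and invariant in the same sense.

The matrix $X=H_2^{-1}J$ is $H_2$-antisymmetric and satisfies $X(x+\alpha)A(x)=A(x)X(x)$. So $H_3=H_2(-X^2)^{1/2}$ is again a smooth invariant positive form. It is symplectic, because $(H_3^{-1}J)^2=-I$. Thus $H_3^{1/2}\in C^\infty(\T,G)$ conjugates $(\alpha,A)$ into $K$.
\end{proof}

\section{Proof of Theorem \ref{thm-flat}}\label{sec-flat}

In this section the continued fraction is that of $\alpha$. We first find $P$ at one point, by a variant of the convergence of renormalization in \cite{AK1,AK2}. We then show that it extends analytically. For cocycles in compact groups, the link between this degree and the accelerations is due to Hou--Pan--Zhou \cite{HPZ}.

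\subsection{The degree at a typical point}

Put
\[
\varphi=\|B\|^2,\qquad a=A^{-1}A',\qquad a_j(x)=A^{(j)}(x)^{-1}a(x+j\alpha)A^{(j)}(x).
\]
The map $(x,u)\mapsto(x+\alpha,B(x+\alpha)A(x)B(x)^{-1}u)$ preserves Haar measure on $\T\times K$. Apply Birkhoff's theorem to the integrable function $u^{-1}B(x)a(x)B(x)^{-1}u$. It follows that
\[
P_*(x)=\lim_{k\to\infty}\frac1k\sum_{j<k}a_j(x)\in\mathfrak g
\]
exists almost everywhere. It satisfies $P_*(x+\alpha)A(x)=A(x)P_*(x)$.

Almost every $x_*$ has the following properties: this limit exists at $x_*$, the Birkhoff averages of $\varphi$ converge at $x_*$, the conjugacy equation holds along its orbit, and $B$ and $P_*$ are approximately continuous at $x_*$. Fix such a point and put $\varphi_j=\varphi(x_*+j\alpha)$. Normalize so that $x_*=0$ and $B(0)=I$, and write $P_0=P_*(0)$. Then
\begin{equation}\label{cesaro}
\|A^{(j)}(0)\|^2\le C\varphi_j,\qquad \sum_{j<k}\varphi_j=k\int\varphi+o(k).
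\end{equation}

\begin{Lemma}\label{lem-limit}
For every $b>0$, as $q\to\infty$,
\begin{equation}\label{limit}
A^{(k)}(0)^{-1}A^{(k)}(x)=e^{kxP_0}+o(1)\quad\text{uniformly in }0\le k\le bq,\ x\in D(b/q).
\end{equation}
Moreover $P_0\in\mathfrak k$. For $k\in\{q_n,q_n+q_{n-1}\}$, the distance from $A^{(k)}(0)$ to the centralizer of $P_0$ in $K$ tends to $0$ as $n\to\infty$.
\end{Lemma}

\begin{proof}
The left side of \eqref{limit} is the ordered product of the matrices $I+xa_j(0)+O(|x|^2\varphi_j)$, $j<k$, and $\|a_j(0)\|\le C\varphi_j$. By \eqref{cesaro} all partial products are bounded. Cut the product into $O(1/\varepsilon)$ blocks of length at most $\varepsilon q$. By \eqref{cesaro} and the definition of $P_0$, a block of length $k'$ equals $e^{k'xP_0}+O(\varepsilon^2)+o(1)$. The total error is $O(\varepsilon)+o(1)$, which proves \eqref{limit}.

Let $k\in\{q_n,q_n+q_{n-1}\}$, so that $|\sigma_k|\le1/q_n$, and fix $t\in\R$. By approximate continuity there are real $x_n$ with $kx_n\to t$ such that $(B,P_*)$ tends to $(I,P_0)$ both at $x_n$ and at $x_n+\sigma_k$. We may choose them in the full measure set where the invariance equations hold. Then every limit point of $A^{(k)}(x_n)$ lies in $K$ and commutes with $P_0$. By \eqref{limit}, the case $t=0$ gives the last claim. The general case then gives $e^{tP_0}\in K$ for all $t$.
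\end{proof}

\subsection{Analytic splitting}

Write $P_0=\sum_d2\pi id\,\Pi_d^0$, with distinct real $d$ and orthogonal projections $\Pi_d^0$.

\begin{Lemma}\label{lem-split}
The numbers $d$ are rational. There are analytic projections $\Pi_d(x)$, $x\in\T$, with $\Pi_d(0)=\Pi_d^0$, $\sum_d\Pi_d=I$, $\Pi_d\Pi_{d'}=0$ for $d\ne d'$, and $\Pi_d(x+\alpha)A(x)=A(x)\Pi_d(x)$.
\end{Lemma}

\begin{proof}
Let $y=\pm y_n$, where $y_n=1/q_n$. Consider the first return cocycle of $(\alpha,A(\cdot+iy))$ to $I_n$. Its return times satisfy $1\le k|y|\le2$. By Lemma \ref{lem-limit}, each return matrix is $o(1)$-close to a matrix which preserves the range of each $\Pi_d^0$ and acts there as $e^{-2\pi kyd}$ times an isometry. By the stability of dominated splittings, the return cocycle has an invariant splitting with projections
\begin{equation}\label{close}
\Pi_d^0+o(1)\quad\text{uniformly on }I_n .
\end{equation}
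The exponents of $(\alpha,A(\cdot+iy))$ on the $d$-th bundle are $-2\pi(d+o(1))y$.

All exponents vanish at $y=0$. By Proposition \ref{prop-ajs} they are linear on $[-y_0,0]$ and on $[0,y_0]$ for some $y_0>0$, with slopes in $2\pi\Q$. Comparing at $\pm y_n$, we see that the exponents are exactly $-2\pi dy$, with multiplicity $\operatorname{rank}\Pi_d^0$. So each $d$ is rational. The same proposition gives holomorphic, $1$-periodic, invariant projections $\Pi_d^\pm$ on $\{0<\pm\im x<y_0\}$. At height $\pm y_n$ they agree almost everywhere with the projections in \eqref{close}, since both come from the Oseledets splitting.

For almost every $x\in I_n$ and all $0\le k<2q_n$, invariance, \eqref{limit} and \eqref{close} give
\[
\Pi_d^\pm(x+k\alpha\pm iy_n)=A^{(k)}(0)\big(\Pi_d^0+o(1)\big)A^{(k)}(0)^{-1}.
\]
The intervals $I_n+k\alpha$ cover $\T$. So by \eqref{cesaro},
\[
\int_\T\|\Pi_d^+(x+iy_n)-\Pi_d^-(x-iy_n)\|\,dx\le o(1)\,\beta_{n-1}\sum_{k<2q_n}\varphi_k\longrightarrow0 .
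\]
Hence $\Pi_d^+$ and $\Pi_d^-$ have the same Laurent coefficients in $e^{2\pi ix}$. The common series converges on both sides of the real axis, hence on $|\im x|<y_0$, and defines $\Pi_d$. The algebraic identities persist by continuity, and \eqref{close} gives $\Pi_d(0)=\Pi_d^0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-flat}}

Let $P=\sum_d2\pi id\,\Pi_d$, and let $l$ be a common denominator of the $d$. Then \eqref{P} holds. Since $P(k\alpha)=A^{(k)}(0)P_0A^{(k)}(0)^{-1}\in\mathfrak g$, by density $P$ is $\mathfrak g$-valued on $\T$. Note that
\begin{equation}\label{unif}
e^{\theta P(x)}=e^{\theta P_0}+O(|x|)\quad\text{uniformly in }\theta\in\R,\qquad e^{\theta P_0}\in K.
\end{equation}
Now (F1) follows from \eqref{hatiter}, \eqref{limit} and \eqref{unif}, and (F2) follows from \eqref{cesaro}. For (F3), suppose that $k\omega$ is within $r$ of an integer. Then $k\alpha$ is within $lr$ of an integer. If $r$ is small, approximate continuity gives $x\in[-r,r]$ such that $B(lx)$ and $B(lx+k\alpha)$ are both close to $I$. So $A^{(k)}(lx)$ is close to $K$, and by \eqref{unif} so is $\hA^{(k)}(x)$. \qed

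\section{Proof of Theorem \ref{thm-form}}\label{sec-form}

In this section the continued fraction is that of $\omega$. We first construct the auxiliary conjugations on shrinking discs. They show that the spectrum of a suitable iterate is almost independent of the phase. We then discard them and construct an invariant projection for $\hA$ itself.

By (F1) and (F3), for every fixed $b$ there are $U_k\in K$ such that, as $n\to\infty$,
\begin{equation}\label{nearK}
\hA^{(k)}(x)=U_k+o(1)\quad\text{uniformly for }k\le bq_{n+1},\ |\sigma_k|\le b\beta_n,\ x\in D(b\beta_n).
\end{equation}

\subsection{Auxiliary conjugations}

The next proposition replaces the scalar cohomological equation which defines the auxiliary rotation in \cite{HWZ}. It also plays the part of the Floquet step in \cite{HY}. Its proof is in the Appendix.

\begin{Proposition}\label{prop-floquet}
There are absolute constants $\mu\in(0,10^{-3})$ and $R_0$ with the following property. Let $R\ge R_0$, and let $W$ be holomorphic on $D(R)$ with $\|W-I\|\le\mu$. Then there is a matrix polynomial $Z$, with $Z(0)=I$ and $\|Z-I\|\le\frac1{10}$ on $D(10)$, such that
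\[
\|Z(t+\tau)^{-1}V(t)Z(t)-Z(\tau)^{-1}V(0)\|\le e^{-\mu R}\qquad(t\in D(5))
\]
whenever $|\tau|\le1$ and $V$ is holomorphic on $D(R)$ with $\|V\|\le e^{\mu R}$ and $V(t+1)W(t)=W(t+\tau)V(t)$.
\end{Proposition}

Let $Y$ be holomorphic on $D(10\beta_n)$, with $Y(0)=I$ and $\|Y-I\|\le\frac12$. For $|\sigma_k|\le\beta_n$ put
\[
F_k(x)=Y(x+\sigma_k)^{-1}\hA^{(k)}(x)Y(x).
\]
We call $Y$ an \emph{$n$-gauge with error $\varepsilon$} if $\|F_k(x)-F_k(0)\|\le\varepsilon$ on $D(5\beta_n)$ for $k=q_n$ and $k=q_{n+1}$.

\begin{Lemma}\label{lem-long}
There is an absolute constant $C_1$ such that the following holds for large $n$. Let $Y$ be an $n$-gauge with error $\varepsilon$. If $|\sigma_k|\le\beta_n$ and $\ell:=1+2k/q_{n+1}\le(C_1\varepsilon)^{-1}$, then
\[
\|F_k(x)^{\pm1}\|\le C_1,\qquad \|F_k(x)-F_k(0)\|\le C_1\ell\varepsilon\qquad(x\in D(4\beta_n)).
\]
\end{Lemma}

\begin{proof}
Take $k_i$ from Lemma \ref{lem-word} and put $G_i(x)=F_{k_i}(0)^{-1}F_{k_i}(x)$. With $q=k_{i+1}-k_i$ and $\sigma=\sigma_{k_i}$,
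\[
G_{i+1}(x)=F_{k_i}(0)^{-1}\big(F_q(\sigma)^{-1}F_q(x+\sigma)\big)F_{k_i}(0)\,G_i(x).
\]
By \eqref{nearK} the bracket is $I+O(\varepsilon)$. We show by induction that $\|F_{k_i}(0)^{\pm1}\|\le12$. If this holds up to $i$, then $G_{i+1}=I+O(\ell\varepsilon)$ with an absolute constant, so $\|G_{i+1}-I\|\le\frac12$ when $C_1$ is large. By (F3), $\|F_{k_{i+1}}(x)^{\pm1}\|\le6$ at some $x\in[-\beta_n,\beta_n]$. This gives the bound for $i+1$. The lemma follows from the estimate on the last $G_i$.
\end{proof}

\begin{Proposition}[Iterative Lemma]\label{prop-gauge}
There are $n_0<n_1<\cdots$ such that $r_j=\beta_{n_j}$ and $Q_j=q_{n_j}$ satisfy
\[
r_{j+1}=O(r_j^{50}),\qquad Q_{j+1}\le r_j^{-50},
\]
and for each $j$ there is an $n_j$-gauge with error $O(r_j^\infty)$.
\end{Proposition}

\begin{proof}
By compactness there is $b_0$ such that every $U\in K$ has a power $U^b$, $1\le b\le b_0$, within $\mu/10$ of $I$. Choose a large constant $\rho_0$, and then a large $n_0$, with $\rho_0r_0\le1$. Put $\rho_j=\rho_0r_0/r_j$, and let $n_{j+1}$ be the least $n$ with $\beta_n\le r_j\rho_j^{-49}$. Then
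\[
\rho_{j+1}\ge\rho_j^{50},\qquad Q_{j+1}\le\frac1{\beta_{n_{j+1}-1}}<\frac{\rho_j^{49}}{r_j}.
\]
This gives the two inequalities. We construct $n_j$-gauges with error $e^{-\sqrt{\rho_j}}$. For $j=0$, \eqref{nearK} allows us to take $Y=I$.

Let $Y$ be the gauge at step $j$, and write $n=n_j$, $n'=n_{j+1}$, $Q=q_{n'}$. By \eqref{nearK} at level $n'$, there is $b\le b_0$ with $\|\hA^{(bQ)}(0)-I\|<\mu/5$. Put $h=b\delta_{n'}$. By Cauchy's estimate $Y(h)=I+O(b_0\rho_j^{-49})$. Lemma \ref{lem-long} applies to $k=bQ$, with $\ell\le1+4b_0\rho_j^{49}$. Hence $\|F_{bQ}-I\|\le\mu$ on $D(\beta_n)$, if $\rho_0$ is large.

We apply Proposition \ref{prop-floquet} to
\[
W(t)=F_{bQ}(ht),\qquad R=\frac{\beta_n}{|h|}\ge\frac{\rho_{j+1}^{49/50}}{b_0}.
\]
For $k\in\{q_{n'},q_{n'+1}\}$ let $V(t)=F_k(ht)$ and $\tau=\sigma_k/h$. Then $|\tau|\le1$, and the commutation relation holds because both of its sides equal $F_{k+bQ}(ht)$. By Lemma \ref{lem-word} and \eqref{nearK}, on $D(\beta_n)$ the matrix $\hA^{(k)}$ is a product of at most $1+4\beta_n/\beta_{n'}\le5b_0R$ factors of norm $1+o(1)$. So $\|V\|\le3(1+o(1))^{5b_0R}\le e^{\mu R}$, if $\rho_0$ and $n_0$ are large.

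Let $Z$ be the resulting polynomial. On $D(10\beta_{n'})$ we have $Y=I+O(\rho_j^{-49})$. Thus $Y(x)Z(x/h)$ is an $n'$-gauge with error $e^{-\mu R}\le e^{-\sqrt{\rho_{j+1}}}$.
\end{proof}

\subsection{Separation of the spectrum}

Fix a large $j$ and its gauge $Y$, and write
\[
n=n_j,\qquad r=r_j,\qquad Q=Q_{j+1},\qquad \delta=\delta_{n_{j+1}},\qquad W=\hA^{(Q)} .
\]
Thus $|\delta|=r_{j+1}=O(r^{50})$ and $Q\le r^{-50}$. By (F1) and (F2),
\begin{equation}\label{tower}
\|\hA^{(k)}(x)\|\le Cr^{-1/2}\qquad(0\le k\le q_{n+1},\ x\in D(4r)).
\end{equation}
Every $x$ with $|\im x|\le r$ equals $x'+k\omega$ mod $1$, with $x'\in D(2r)$ and $0\le k<q_{n+1}$. Every integer $k\ge0$ equals $k'+k''$, with $k'\ge0$, $|\sigma_{k'}|\le r$ and $0\le k''<q_{n+1}$. So \eqref{tower} and Lemma \ref{lem-long} give
\begin{equation}\label{growth}
\|\hA^{(k)}\|_r\le Cr^{-1}\qquad(0\le k\le r^{-100}).
\end{equation}

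\begin{Lemma}\label{lem-gap}
There are a Krein basis $T_0$ with $\|T_0\|\le C$ and a unitary $U=\diag(\lambda^+_1,\dots,\lambda^+_m,\lambda^-_1,\dots,\lambda^-_m)$ such that
\begin{equation}\label{gap}
T_0^{-1}W(0)T_0=U+O(r^{10}),\qquad |\lambda_a^+-\lambda_b^-|\ge r\ \text{ for all }a,b.
\end{equation}
Moreover, for every $x$ with $|\im x|\le r$ there is $T_x$ with $\|T_x^{\pm1}\|\le Cr^{-1/2}$ and $T_x^{-1}W(x)T_x=U+O(r^{10})$.
\end{Lemma}

\begin{proof}
Let $N=\lfloor r^{-10}\rfloor$. By Lemma \ref{lem-long}, $W$ is bounded on $D(4r)$, and the products $\hA^{(kQ)}(0)=W((k-1)\delta)\cdots W(0)$, $k\le N$, are bounded. By Cauchy's estimate each factor is $W(0)+O(N|\delta|/r)$. As $N^2|\delta|/r\to0$, the powers $W(0)^k$, $k\le N$, are bounded as well. Also $W(0)$ commutes with $P_0=P(0)$ up to $O(\delta)$, by \eqref{P} and \eqref{hatiter}.

Let $H_0$ be the average of $M^*M$ over $M=W(0)^ke^{sP_0}$, $0\le k<N$, $s\in[0,l]$. Then $H_0^{\pm1}$ are bounded, $H_0$ is invariant under $e^{sP_0}$, and $W(0)^*H_0W(0)=H_0+O(r^{10})$.

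The matrix $S=H_0^{-1}\cK$ is $H_0$-self-adjoint, with spectrum in a fixed compact subset of $\R\setminus\{0\}$. It commutes with $P_0$, and it commutes with $W(0)$ up to $O(r^{10})$. By a contour integral, the same holds for $\sign S$. The form $H_0'=\cK\sign S=H_0|S|$ is positive, bounded with bounded inverse, and invariant under $W(0)$ up to $O(r^{10})$. The joint eigenspaces of $\sign S$ and $P_0$ are $H_0'$-orthogonal.

Discard the blocks of $W(0)$ between different joint eigenspaces and take the $H_0'$-unitary part of what remains. This changes $W(0)$ by $O(r^{10})$. Diagonalize the result in an $H'_0$-orthonormal basis $T_0$ adapted to the joint eigenspaces, with the positive ones listed first. Then $T_0$ is a Krein basis, the first part of \eqref{gap} holds, and $T_0^{-1}P_0T_0=\diag(2\pi id_a^\pm)$ with $d_a^\pm\in\frac1l\Z$.

In this basis $A^{(Q)}(0)=W(0)e^{\theta_QP_0}$ is within $O(r^{10})\le Q^{-1/50}$ of $\diag(\lambda_a^\pm e^{2\pi id_a^\pm\theta_Q})$. Use non-resonance for the finitely many values $s=d_a^+-d_b^-$. For large $j$ it gives $|\lambda_a^+-\lambda_b^-|>Q^{-1/50}\ge r$.

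Finally, let $x=x'+k\omega$ as above, and put $\Gamma=\hA^{(k)}Y$ on $D(4r)$. Then $\|\Gamma^{\pm1}\|\le Cr^{-1/2}$ and
\[
W(x)=\Gamma(x'+\delta)F_Q(x')\Gamma(x')^{-1}.
\]
Here $\Gamma(x')^{-1}\Gamma(x'+\delta)=I+O(\delta r^{-2})$ by Cauchy's estimate, and $F_Q(x')=W(0)+O(\delta/r)+O(r^\infty)$ by Lemma \ref{lem-long}. Take $T_x=\Gamma(x')T_0$.
\end{proof}

Let $\gamma$ be the boundary of the union of the discs of radius $r/2$ about the $\lambda_a^+$, and put
\[
\cP(M)=\frac1{2\pi i}\oint_\gamma(z-M)^{-1}dz .
\]
Suppose that $|\im x|\le r$, and that $M,M'$ are within $r^3$ of $W(x)$. By Lemma \ref{lem-gap} their resolvents are $O(r^{-2})$ on $\gamma$, which has length $O(r)$. Hence
\begin{equation}\label{riesz}
\|\cP(M)\|\le Cr^{-1},\qquad\|\cP(M)-\cP(M')\|\le Cr^{-3}\|M-M'\| .
\end{equation}
The projection $\Pi^0=\cP(W)$ is holomorphic and $1$-periodic on $|\im x|\le r$. By \eqref{gap},
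\begin{equation}\label{at0}
2\Pi^0(0)-I=T_0\Sigma T_0^{-1}+O(r^9).
\end{equation}

\subsection{KAM step}

We now correct $\Pi^0$ to an almost invariant projection. This is a version of the ``cheap trick'' of \cite{FK1,AFK}, written in the manner of adiabatic theory \cite{N}. It uses only the separation in \eqref{gap}.

Let $\cX_s$, $s\le r$, be the set of $1$-periodic holomorphic projections on $|\im x|\le s$ with $\|\Pi\|_s\le r^{-2}$. Write $\Pi_\delta=\Pi(\cdot+\delta)$, and define
\[
\Theta_\Pi=I+(\Pi_\delta-\Pi)(2\Pi-I),\qquad \Psi(\Pi)=\cP(\Theta_\Pi^{-1}W).
\]
Then $\Theta_\Pi\Pi=\Pi_\delta\Theta_\Pi$, and so
\begin{equation}\label{defect}
W\Pi-\Pi_\delta W=\Theta_\Pi\,[\Theta_\Pi^{-1}W,\Pi].
\end{equation}
Put $\kappa=|\delta|^{1/2}=O(r^{25})$. For $\Pi,\Pi'\in\cX_s$, Cauchy's estimate gives
\[
\|\Theta_\Pi-I\|_{s-\kappa}\le C\kappa r^{-4},\qquad\|\Theta_\Pi-\Theta_{\Pi'}\|_{s-\kappa}\le C\kappa r^{-2}\|\Pi-\Pi'\|_s .
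\]
By \eqref{growth} and \eqref{riesz}, $\Psi$ maps $\cX_s$ to $\cX_{s-\kappa}$, and
\begin{equation}\label{contract}
\|\Psi(\Pi)-\Pi^0\|_{s-\kappa}=O(r^{17}),\qquad \|\Psi(\Pi)-\Psi(\Pi')\|_{s-\kappa}\le\tfrac12\|\Pi-\Pi'\|_s .
\end{equation}
Let $\nu=\lfloor r/(10\kappa)\rfloor\ge|\delta|^{-1/3}$, and define $\Pi_j=\Psi^\nu(\Pi^0)\in\cX_{9r/10}$. Then $\Pi_j=\Pi^0+O(r^{17})$ and $\|\Psi(\Pi_j)-\Pi_j\|_{3r/4}=O(\delta^\infty)$. Since $\Psi(\Pi)$ commutes with $\Theta_\Pi^{-1}W$, \eqref{defect} yields
\begin{equation}\label{Winv}
\|W\Pi_j-\Pi_j(\cdot+\delta)W\|_{3r/4}=O(\delta^\infty).
\end{equation}
This property almost determines $\Pi_j$.

\begin{Lemma}\label{lem-unique}
Let $\Pi\in\cX_{3r/4}$ satisfy $\|\Pi(0)-\Pi^0(0)\|\le\frac14$ and $e:=\|W\Pi-\Pi_\delta W\|_{3r/4}\le r^6$. Then $\|\Pi-\Pi_j\|_{r/2}\le Cr^{-5}e+O(\delta^\infty)$.
\end{Lemma}

\begin{proof}
We work on the strip of width $3r/4-\kappa$. By \eqref{defect} and the contour integral, $\|[\Psi(\Pi),\Pi]\|\le Cr^{-3}e$. Put $\Delta=\Pi-\Psi(\Pi)$. As $\Pi$ and $\Psi(\Pi)$ are projections,
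\[
\Delta-\Delta^3=(\Pi+\Psi(\Pi)-I)\,[\Psi(\Pi),\Pi].
\]
So $\|\Delta-\Delta^3\|\le Cr^{-5}e=O(r)$. At each point, therefore, either $\|\Delta\|\le2Cr^{-5}e$ or $\|\Delta\|>\frac12$. The first case holds at $0$, hence everywhere by connectedness. By \eqref{contract}, on the strip of width $r/2$ we get $\|\Psi^\nu(\Pi)-\Pi\|\le4Cr^{-5}e$ and $\|\Psi^\nu(\Pi)-\Pi_j\|\le2^{1-\nu}r^{-2}$.
\end{proof}

\begin{Lemma}\label{lem-step}
As $j\to\infty$,
\[
\|\hA\,\Pi_j-\Pi_j(\cdot+\omega)\hA\|_{r_j/2}=O(r_{j+1}^\infty),\qquad \|\Pi_j-\Pi_{j-1}\|_{r_j/2}=O(r_j^\infty).
\]
Moreover, $\|\Pi_j(0)\|\le C$ and $\re\big(\cK(2\Pi_j(0)-I)\big)\ge cI$, with $C,c>0$ independent of $j$.
\end{Lemma}

\begin{proof}
The last claims follow from \eqref{at0}, since $\cK T_0\Sigma T_0^{-1}=(T_0^{-1})^*T_0^{-1}$.

Let $\Pi=\hA^{-1}\Pi_j(\cdot+\omega)\hA$. It lies in $\cX_{3r/4}$. Since $\hA(x+\delta)W(x)=W(x+\omega)\hA(x)$, it satisfies \eqref{Winv} as well. The same identity gives $\hA(0)^{-1}W(\omega)\hA(0)=W(0)+O(\delta)$, so $\Pi(0)=\Pi^0(0)+o(1)$ by \eqref{riesz}. Lemma \ref{lem-unique} now gives the first estimate.

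Next let $\Pi=\Pi_{j-1}$, which lies in $\cX_r$. Iterate the first estimate for $j-1$ a total of $Q$ times, using \eqref{growth}. This gives $\|W\Pi-\Pi_\delta W\|_r=O(r^\infty)$. The second estimate will follow from Lemma \ref{lem-unique} once we check that $\Pi(0)=\Pi^0(0)+o(1)$.

Put $\Xi=T_0^{-1}(2\Pi(0)-I)T_0$. It is bounded, $\Xi^2=I$ and $\re(\Sigma\Xi)\ge0$. Since $\Pi(\delta)-\Pi(0)=O(\delta r^{-3})$, it commutes with $U$ up to $O(r^{10})$. By the separation in \eqref{gap}, it commutes with $\Sigma$ up to $O(r^9)$. So $X=\Sigma\Xi$ satisfies $X^2=I+O(r^9)$ and $\|(I+X)^{-1}\|\le1$. Hence $X=I+O(r^9)$, that is, $\Xi=\Sigma+O(r^9)$. We conclude by \eqref{at0}.
\end{proof}

\subsection{Proof of Theorem \ref{thm-form}}

By Lemma \ref{lem-step} and Cauchy's estimates, $\|\Pi_j-\Pi_{j-1}\|_{C^k(\T)}=O(r_j)$ for every $k$. So $\Pi_j$ converges in $C^\infty(\T)$ to a projection $\Pi$ with $\Pi(x+\omega)\hA(x)=\hA(x)\Pi(x)$. Put
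\[
H(x)=\re\big(\cK(2\Pi(x)-I)\big).
\]
As $\hA$ preserves the Krein form, $\hA(x)^*H(x+\omega)\hA(x)=H(x)$. In particular $\det H$ is invariant under the rotation, hence constant. Since $H(0)\ge cI$ and $\T$ is connected, $H$ is positive definite everywhere. \qed

\section{Appendix: Proof of Proposition \ref{prop-floquet}}

Interpolation of iterates was used in \cite{GV} to embed near-identity maps in flows, and we use it in the same spirit. Below, $C$ denotes absolute constants independent of $\mu$. We put $L=\lfloor\mu R\rfloor$, which is large when $R_0$ is.

Let $(\mathcal Nf)(t)=f(t+1)W(t)-f(t)$ and $c_j=(\mathcal N^jI)(0)$. For $\kappa\ge2$ and $\kappa\le\rho\le R$, Cauchy's estimate gives
\[
\sup_{D(\rho-\kappa)}\|\mathcal Nf\|\le\Big(\mu+\frac4\kappa\Big)\sup_{D(\rho)}\|f\| .
\]
Using this $j$ times with $\kappa=R/j$, we get $\|c_j\|\le(5\mu)^j$ for $j\le L$. Define
\[
Z(t)=\sum_{j=0}^L\binom tj c_j .
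\]
Since $\big|\binom tj\big|\le\binom{|t|+j-1}{j}$, we have $\|Z(t)-I\|\le(1-5\mu)^{-|t|}-1$. This is at most $\frac1{10}$ on $D(10)$ and at most $C^L$ on $D(R)$. For integers $0\le k\le L$,
\[
Z(k)=\big((1+\mathcal N)^kI\big)(0)=W(k-1)\cdots W(0).
\]

Let $f$ be holomorphic on $D(R/2)$. Lagrange interpolation at the nodes $0,\dots,L-1$, with Hermite's formula for the remainder, gives
\begin{equation}\label{interp}
\sup_{D(L+1)}\|f\|\le C^L\max_{0\le k<L}\|f(k)\|+(C\mu)^L\sup_{D(R/2)}\|f\| .
\end{equation}
Indeed, on $D(L+1)$ the moduli of the Lagrange polynomials add up to at most $(4L)^{L-1}/(L-1)!$, and the remainder is at most $2\big(2L/(R/2-L)\big)^L\sup\|f\|$.

The defect $e(t)=Z(t+1)-W(t)Z(t)$ vanishes at the nodes and is bounded by $C^L$ on $D(R/2)$. By \eqref{interp}, $\|e\|\le(C\mu)^L$ on $D(L+1)$.

Given $V$ and $\tau$, put $V_0=Z(\tau)^{-1}V(0)$ and
\[
f(t)=V(t)Z(t)-Z(t+\tau)V_0 .
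\]
Both $V_0$ and $f$ are bounded by $C^L$, the latter on $D(R/2)$. We have $f(0)=0$, and the commutation relation gives
\[
f(k+1)=W(k+\tau)f(k)-e(k+\tau)V_0\qquad(0\le k<L).
\]
So $\|f(k)\|\le(C\mu)^L$ at all nodes. By \eqref{interp} again, $\|f\|\le(C\mu)^L$ on $D(5)$. Choose $\mu$ so small that $C\mu\le e^{-2}$ for this last constant $C$. Then $\|Z(t+\tau)^{-1}f(t)\|\le2e^{-2L}\le e^{-\mu R}$ on $D(5)$, as required. \qed

\begin{thebibliography}{99}

\bibitem{AF} F. Argentieri and B. Fayad, Reducibility without KAM, arXiv:2305.16977.

\bibitem{A} A. Avila, On the Kotani--Last and Schr\"odinger conjectures, J. Amer. Math. Soc. 28 (2015).

\bibitem{AFK} A. Avila, B. Fayad and R. Krikorian, A KAM scheme for $SL(2,\R)$ cocycles with Liouvillean frequencies, Geom. Funct. Anal. 21 (2011).

\bibitem{AJS} A. Avila, S. Jitomirskaya and C. Sadel, Complex one-frequency cocycles, J. Eur. Math. Soc. 16 (2014).

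\bibitem{AK1} A. Avila and R. Krikorian, Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles, Ann. of Math. 164 (2006).

\bibitem{AK2} A. Avila and R. Krikorian, Monotonic cocycles, Invent. Math. 202 (2015).

\bibitem{CGYZ} H. Cheng, L. Ge, J. You and Q. Zhou, Global rigidity for ultra-differentiable quasiperiodic cocycles and its spectral applications, Adv. Math. 409 (2022).

\bibitem{DS} E. Dinaburg and Ya. Sinai, The one-dimensional Schr\"odinger equation with a quasiperiodic potential, Funct. Anal. Appl. 9 (1975).

\bibitem{E} L. H. Eliasson, Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation, Comm. Math. Phys. 146 (1992).

\bibitem{FK1} B. Fayad and R. Krikorian, Rigidity results for quasiperiodic $SL(2,\R)$-cocycles, J. Mod. Dyn. 3 (2009).

\bibitem{FK2} B. Fayad and R. Krikorian, Some questions around quasi-periodic dynamics, Proc. ICM 2018, arXiv:1809.10375.

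\bibitem{GV} V. Gelfreich and A. Vieiro, Interpolating vector fields for near identity maps and averaging, Nonlinearity 31 (2018).

\bibitem{HPZ} X. Hou, Y. Pan and Q. Zhou, Dynamical classification of analytic one-frequency quasi-periodic $SO(3,\R)$-cocycles, arXiv:2311.17537.

\bibitem{HWZ} X. Hou, J. Wang and Q. Zhou, Absolutely continuous spectrum of multifrequency quasiperiodic Schr\"odinger operator, J. Funct. Anal. 279 (2020).

\bibitem{HY} X. Hou and J. You, Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems, Invent. Math. 190 (2012).

\bibitem{KS} S. Kotani and B. Simon, Stochastic Schr\"odinger operators and Jacobi matrices on the strip, Comm. Math. Phys. 119 (1988).

\bibitem{Kr} R. Krikorian, Global density of reducible quasi-periodic cocycles on $\T^1\times SU(2)$, Ann. of Math. 154 (2001).

\bibitem{KWYZ} R. Krikorian, J. Wang, J. You and Q. Zhou, Linearization of quasiperiodically forced circle flows beyond Brjuno condition, Comm. Math. Phys. 358 (2018).

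\bibitem{MMG} V. Maslov, S. Molchanov and A. Gordon, Behavior of generalized eigenfunctions at infinity and the Schr\"odinger conjecture, Russian J. Math. Phys. 1 (1993).

\bibitem{N} G. Nenciu, Linear adiabatic theory. Exponential estimates, Comm. Math. Phys. 152 (1993).

\bibitem{P} Y. Pan, Renormalization of symplectic quasi-periodic cocycles, PhD thesis, 2023.

\bibitem{X} D. Xu, Density of positive Lyapunov exponents for symplectic cocycles, J. Eur. Math. Soc. 21 (2019).

\bibitem{ZW} Q. Zhou and J. Wang, Reducibility results for quasiperiodic cocycles with Liouvillean frequency, J. Dynam. Differential Equations 24 (2012).

\end{thebibliography}

\end{document}
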